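# Bounded multiplicities for p-adic spherical varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a $p$-adic field $F$, and let $H$ be any spherical subgroup. We prove that $\dim\operatorname{Hom}_{H(F)}(\pi,\chi)$ is finite, and is bounded independently of the irreducible representation $\pi$ of $G(F)$ and the character $\chi$ of $H(F)$. There is no restriction on $p$, and no construction of supercuspidal representations is used.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ and $G$ a connected reductive $F$-group. An $F$-subgroup $H$ is *spherical* if a Borel subgroup of $G_{\bar F}$ has an open orbit on $G/H$. Symmetric subgroups are examples. All representations and characters of $p$-adic groups below are smooth and complex.

Gurevich and Offen [GO] study when integrals of matrix coefficients over a symmetric subgroup converge, and when they produce all invariant linear forms. Behind these questions, and behind the local relative Langlands program [SV], lies a more basic one: how large can the space of invariant forms be? It has been conjectured that for spherical $H$ its dimension is finite, and even bounded independently of the representation (see [AA1, §1] and [AS]). Over $\mathbb R$ this is a theorem of Kobayashi and Oshima [KO].

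Apart from results on particular pairs, the following was known over $p$-adic fields.

- Finiteness holds for symmetric spaces (Delorme [De]).
- Finiteness holds for wavefront spherical varieties of split groups (Sakellaridis and Venkatesh [SV, Theorem 5.1.5]).
- Boundedness holds for symmetric spaces and unramified characters, if $G$ is tamely ramified and $p>\operatorname{rank}G+1$ (Dagan [Da], building on [AA2]).

We prove both finiteness and boundedness for all spherical subgroups.

**Theorem A.** *Let $H\subset G$ be spherical. There is a constant $C=C(F,G,H)$ such that*
$$\dim\operatorname{Hom}_{H(F)}(\pi,\chi)\le C$$
*for every irreducible representation $\pi$ of $G(F)$ and every character $\chi$ of $H(F)$.*

The group $H$ need not be reductive, and $\chi$ may be nontrivial on its unipotent radical. We deduce Theorem A from a statement about supports.

**Theorem B.** *Let $G$ be semisimple, $H$ connected and spherical, and $H^\flat\subset H(F)$ an open subgroup of finite index. There is a constant $C$ with the following property. Let $\pi$ be an irreducible supercuspidal representation and $\chi$ a character of $H^\flat$. Then there are a compact open subgroup $J$, a $J$-eigenvector $v_0\ne0$ in $\pi$, and at most $C$ double cosets $JgH(F)$, outside which all the functions*
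$$g\mapsto \ell(\pi(g^{-1})v_0),\qquad \ell\in\operatorname{Hom}_{H^\flat}(\pi,\chi),$$
*vanish.*

**Corollary C.** *Let $H\subset G$ be spherical, and put $\mathcal S=C_c^\infty(G(F)/H(F))$.*

1. *For every compact open subgroup $K$, the Hecke module $\mathcal S^K$ is finitely generated. For irreducible $\pi$, all the spaces $\operatorname{Ext}^i_{G(F)}(\mathcal S,\pi)$ are finite-dimensional.*
2. *Suppose $G$ is semisimple and $H(F)$ is unimodular. Then every $H(F)$-invariant form on an irreducible supercuspidal $\pi$ is $v\mapsto\int_{H(F)}\tilde v(\pi(h)v)\,dh$ for some $\tilde v\in\tilde\pi$.*

Part 2 answers the question of [GO] for supercuspidal representations of these pairs. The symmetric case is due to Zhang [Zh].

**Scope.** For quasi-split $G$, sphericity is necessary even for finiteness. Indeed, if $H$ is not spherical, there is a nonconstant $H$-invariant $F$-rational function $f$ on $G/B$. The bounded functions $\varphi\circ f$, for $\varphi\in C_c^\infty(F)$, give infinitely many independent invariant forms on the smooth measures on $(G/B)(F)$, a representation of finite length.

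Our constant is not effective, and we do not address its conjectured independence of $F$ [AA2]. For groups that are not quasi-split, we do not treat the weaker hypothesis that a minimal $F$-parabolic subgroup has an open orbit.

**Method.** We take an ultraproduct of potential counterexamples to Theorem B. In §§3–4 we attach to it a semisimple element $s$, a twisted Levi subgroup $G'$, and a group $J$ resembling those of Yu [Yu]. In §5 we show that each point of the support minimizes certain norms along an orbit in a twisted cotangent bundle. In §6 we show that the generic orbits which occur are of finitely many types. In §7 we combine these two facts to count the $J$-orbits in the support.

The argument adapts Howe's contraction of nilpotent $K$-types [H1] and Bernstein's proof of uniform admissibility [Be]. Sections 5–7 are inspired by Kempf–Ness theory, by Knop's work on the moment map [Kn], and by the invariant valuations of Luna and Vust.

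## 2. Reductions and tools

Let $\mathcal O$ be the ring of integers of $F$ and $\varpi$ a uniformizer, with $|\varpi|=q^{-1}$. Let $\psi$ be an additive character trivial on $\mathcal O$ but not on $\varpi^{-1}\mathcal O$. Norms on vector spaces are sup norms in some basis.

### 2.1. Theorem B implies Theorem A

In Theorem B, the form $\ell$ is determined by the displayed function, and hence by one value on each double coset $JgH^\flat$. So $\dim\operatorname{Hom}_{H^\flat}(\pi,\chi)\le C[H(F):H^\flat]$.

Now let $G$ be reductive with connected centre $Z$, and let $\pi$ be supercuspidal. We may assume $H$ connected. The group $H_1=(HZ\cap G_{\rm der})^\circ$ is spherical in $G_{\rm der}$, and $H^\flat=H_1(F)\cap H(F)Z(F)$ is open of finite index in $H_1(F)$. All forms in $\operatorname{Hom}_{H(F)}(\pi,\chi)$ transform under $H^\flat$ by a single character. The restriction of $\pi$ to $G_{\rm der}(F)$ is a sum of at most $[G(F):Z(F)G_{\rm der}(F)]$ irreducible supercuspidal representations. This gives Theorem A for supercuspidal $\pi$.

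A general $\pi$ is a quotient of $\operatorname{Ind}_P^G\sigma$. Here $P=MU$ is one of finitely many standard parabolic subgroups, and $\sigma$ is irreducible and supercuspidal. A Borel subgroup has finitely many orbits on $G/H$ [Br, V1]. It follows that the image $H_g$ of $P\cap gHg^{-1}$ in $M$ is spherical for every $g$. By finiteness of Galois cohomology, it also follows that $P(F)\backslash G(F)/H(F)$ is finite. The filtration by double cosets and Frobenius reciprocity [BZ] give
$$\dim\operatorname{Hom}_{H(F)}(\pi,\chi)\le\sum_g\dim\operatorname{Hom}_{(P\cap gHg^{-1})(F)}(\sigma,\chi_g)$$
for certain characters $\chi_g$. The map $(P\cap gHg^{-1})(F)\to H_g(F)$ is onto, since its kernel is unipotent. A term vanishes unless $\chi_g$ factors through this map, and then the supercuspidal case bounds it. ∎

From now on $G,H,H^\flat$ are as in Theorem B. We write $g\xi$ for the adjoint action and $\langle\ ,\ \rangle$ for the Killing form.

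### 2.2. Characters

Fix an embedding $G\subset GL_N$. For $e_0\ge2$, let $\mathcal D$ be the set of $Y\in\mathfrak g(F)$ whose eigenvalues have absolute value at most $|p|^{e_0}$. The exponential converges on $\mathcal D$ and is $G(F)$-equivariant.

**Lemma 2.1.** *If $e_0$ is large, then $\exp(\mathfrak h\cap\mathcal D)\subset H^\flat$, and for every character $\chi$ of $H^\flat$ there is a linear form $\eta$ on $\mathfrak h/[\mathfrak h,\mathfrak h]$ with $\chi(\exp Y)=\psi(\eta(Y))$ on $\mathfrak h\cap\mathcal D$.*

*Proof.* The first claim follows from $\exp(kY)=\exp(Y)^k$. Take a Levi decomposition $H=R\ltimes U$. The divisible group $U(F)$ lies in $H^\flat$. On it, $\chi=\psi\circ\lambda\circ\log$ for a linear form $\lambda$ fixed by the Zariski dense subgroup $H^\flat$. So $\chi$ is trivial on $[H,U](F)$.

An open subgroup of finite index in the semisimple group $R_{\rm der}(F)$ has finite abelianization. Hence $\chi^k$ is trivial on $H^\flat\cap H_{\rm der}(F)$ for some $k$ independent of $\chi$, and so comes from a character of $H^{\rm ab}(F)$. The exponential of $H^{\rm ab}$ is a homomorphism on an open subgroup of its Lie algebra that contains the image of $\mathfrak h\cap\mathcal D$. Thus the formula holds for $\chi^k$. It holds for $\chi$ after replacing $\mathcal D$ by $k\mathcal D$. ∎

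Fix such an $e_0$.

### 2.3. Integrals of matrix coefficients

An irreducible supercuspidal $\pi$ has an invariant inner product, and its matrix coefficients have compact support.

**Lemma 2.2.** *Let $S\subset G(F)$ be a closed unimodular subgroup, $\chi$ a unitary character of $S$, and*
$$B(v,u)=\int_S\chi(h)^{-1}(\pi(h)v,u)\,dh.$$
*If $\ell(v)\ne0$ for some $\ell\in\operatorname{Hom}_S(\pi,\chi)$, then $B(v,v)\neq0$.*

*Proof.* Fix $u\ne0$. For a suitable Haar measure, Schur orthogonality gives $v=\int(v,\pi(g)u)\pi(g)u\,dg$. Therefore
$$\ell(v)=\int_{S\backslash G(F)}B(v,\pi(g)u)\,\ell(\pi(g)u)\,dg. \tag{1}$$
So $B(v,\pi(g)u)\ne0$ for some $g$. Applying (1) to the form $B(\cdot,v)$ gives $B(v,v)=\int|B(v,\pi(g)u)|^2dg>0$. ∎

*Proof of Corollary C, assuming Theorem B.* The assertions of part 1 are proved in [AAG] and [AS, §3] under the assumption that multiplicities are finite. Theorem A supplies this assumption. For part 2, apply Theorem B to $H^\circ$, and take $S=H(F)$ and $u=v_0$ in (1). The integral becomes a finite sum over points independent of $v$. So $\ell=B(\cdot,u')$ for some $u'\in\pi$. ∎

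### 2.4. The orbit method

Put $\mathfrak k=\mathfrak g(F)\cap p^{e_0+1}M_N(\mathcal O)$. For an $\mathcal O$-lattice $\Lambda\subset\mathfrak g(F)$, put $\Lambda^*=\{\xi:\langle\xi,\Lambda\rangle\subset\mathcal O\}$. Call $\Lambda$ *uniform* if it lies in a conjugate of $\mathfrak k$ and $[\Lambda,\Lambda]\subset p^2\Lambda$. Then $\exp\Lambda$ is a group, $\exp$ preserves Haar measure, and the Campbell–Hausdorff formula gives
$$\log(e^Ye^Z)\in Y+Z+p^{-1}[\Lambda,\Lambda]\qquad(Y,Z\in\Lambda).$$
So if $\langle\xi,[\Lambda,\Lambda]\rangle\subset p\mathcal O$, then $\psi_\xi(\exp Y)=\psi(\langle\xi,Y\rangle)$ is a character of $\exp\Lambda$. Let $\pi[\Lambda,\xi]$ be the corresponding eigenspace, and $e[\Lambda,\xi]$ the projector onto it. Comparing characters on $\exp(\Lambda_1\cap g\Lambda_2)$ gives
$$e[\Lambda_1,\xi_1]\,\pi(g)\,e[\Lambda_2,\xi_2]\ne0\ \Longrightarrow\ (\xi_1+\Lambda_1^*)\cap g(\xi_2+\Lambda_2^*)\ne\emptyset. \tag{2}$$

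We use Kirillov's character formula in the following form, valid for every $p$ [H2, Ja, BS]. If $\Theta$ is an irreducible character of $\exp(p^{-1}\mathfrak k)$, then $\Theta\circ\exp$ is, on $\mathfrak k$, a nonnegative combination of additive characters.

**Lemma 2.3.** *For irreducible $\pi$ there is a nonempty set $\Xi\subset\mathfrak g(F)$ such that:*

1. *$g\Xi\subset\Xi+\mathfrak k^*+g\mathfrak k^*$ for all $g\in G(F)$;*
2. *if $\xi\in\Xi$, $\Lambda\subset\mathfrak k$ is uniform, and $\psi_\xi$ is a character of $\exp\Lambda$, then $\pi[\Lambda,\xi]\neq0$.*

*Proof.* For a lattice $\Lambda$ in a conjugate of $\mathfrak k$, put
$$\mu_\Lambda(\xi)=\operatorname{vol}(\Lambda)^{-1}\operatorname{tr}\int_\Lambda\psi(-\langle\xi,Y\rangle)\pi(\exp Y)\,dY.$$
Then $\mu_{g\Lambda}(g\xi)=\mu_\Lambda(\xi)$, and Kirillov's formula gives $\mu_{\mathfrak k}\ge0$. For $\Lambda\subset\mathfrak k$, the number $\mu_\Lambda(\xi)$ is the sum of $\mu_{\mathfrak k}$ over $(\xi+\Lambda^*)/\mathfrak k^*$. Take $\Xi=\{\mu_{\mathfrak k}>0\}$.

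If $\xi\in\Xi$, then $\mu_{\mathfrak k\cap g\mathfrak k}(g\xi)=\mu_{g^{-1}\mathfrak k\cap\mathfrak k}(\xi)>0$, which proves part 1. In part 2, $\dim\pi[\Lambda,\xi]=\mu_\Lambda(\xi)>0$. ∎

### 2.5. Contraction

**Lemma 2.4.** *Let a reductive $F$-group $G'$ act linearly on a normed $F$-space $V$. Let $f_1,\dots,f_r$ be homogeneous generators, of positive degree, of the algebra of invariants. There are $\varepsilon>0$ and a finite set $\mathcal F\subset G'(F)$ such that, if $|z|\le1$ and all $|f_i(z)|\le\varepsilon$, then $|gz|<1$ for some $g\in\mathcal F$.*

*Proof.* By Kempf [Ke], a rational common zero of the $f_i$ is contracted to $0$ by an $F$-rational cocharacter. So the open sets $\{z:|gz|<1\}$ cover the compact set of common zeros in the unit ball. Take a finite subcover. On its complement in the unit ball, $\max_i|f_i|$ is bounded away from zero. ∎

## 3. The ultraproduct

Suppose Theorem B is false. Choose $(\pi_i,\chi_i)$ for which every choice of $(J,v_0)$ needs more than $i$ double cosets. Let $\eta_i$ and $\Xi_i$ be given by Lemmas 2.1 and 2.3. Fix a nonprincipal ultrafilter on $\mathbb N$. Let $\mathbb F$ be the ultrapower of $F$, and let $\pi,\eta,\Xi$ be the ultraproducts of these objects.

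An *internal* object is an ultraproduct of ordinary ones. By Łoś's theorem, §2 applies to internal objects. Lattices and compact sets over $F$ are tacitly replaced by their ultrapowers. The words "constant" and "finite", the symbol $O(\cdot)$, and the integers $m,c,k$ below always refer to ordinary numbers.

The absolute value $|\cdot|$ on $\mathbb F$ takes hyperreal values. The bounded elements form a valuation ring $\mathcal R\supset F$. Its maximal ideal $\mathfrak m$ consists of the infinitesimals, and $\mathcal R/\mathfrak m=F$ by local compactness. We write $\|\cdot\|$ for the corresponding multiplicative valuation, and a bar for reduction. Thus $\|a\|\le\|b\|$ means $|a|=O(|b|)$. The value group is divisible.

Since $F$ has finitely many extensions of each degree, $\mathbb K=\mathbb F\otimes_F\bar F$ is algebraically closed. It is the union of the ultrapowers of the finite extensions of $F$. Its ring $\mathcal R_{\mathbb K}$ of bounded elements has residue field $\bar F$ and the same value group.

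We use two consequences of quantifier elimination for algebraically closed, nontrivially valued fields (Robinson [Ro]).

- Every extension of such fields is elementary.
- Two valued extensions of a valued field embed over it in a common algebraically closed valued field.

### 3.1. A normal form

Let $\mathfrak t$ be a Cartan subalgebra defined over $F$, with absolute Weyl group $W$. Call $s\in\mathfrak t(\mathbb F)$ *reduced* if every root value $\alpha(s)$ is zero or unbounded.

For any $s\in\mathfrak t(\mathbb F)$, the roots with $\alpha(s)$ bounded form a Galois-stable set containing every root in its $\mathbb Q$-span. They are therefore the roots of a connected reductive $F$-subgroup $G'$, the centralizer of a torus. Projection to the centre of $\mathfrak g'$ changes $s$ by a bounded amount and makes it reduced.

Let $s$ be reduced, so that $\mathfrak g'$ is its centralizer. Put $\mathfrak g''=\mathfrak g'^\perp$. Grouping the root spaces according to the value $\|\alpha(s)\|$ gives an orthogonal decomposition $\mathfrak g''=\bigoplus\mathfrak g_i$ into $G'$-modules defined over $F$. Choose $t_i\in\mathfrak m$ with $\|t_i^2\alpha(s)\|=1$ for the roots in $\mathfrak g_i$. Let $\tau$ act by $1$ on $\mathfrak g'$ and by $t_i$ on $\mathfrak g_i$. It is self-adjoint and commutes with $G'$. Put
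$$\mathfrak j=\tau\mathfrak g(\mathcal R),\qquad \mathfrak j^\vee=\tau^{-1}\mathfrak g(\mathcal R),\qquad\Omega=s+\mathfrak j^\vee.$$

The ultrametric inequality for $(\alpha+\beta)(s)$ gives
$$[\tau\mathfrak g''(\mathcal R),\tau\mathfrak g''(\mathcal R)]\subset\mathfrak m\mathfrak j. \tag{3}$$
So $\mathfrak j$ is a Lie algebra. The map $\sigma Y=\tau[\tau Y,s]$ is an automorphism of $\mathfrak g''(\mathcal R)$. Consequently $[\mathfrak j,\Omega]\subset\mathfrak j^\vee$.

For $Y\in\mathfrak g''(\mathcal R)$, put $n(Y)=\exp(\tau Y)$. Note that if a bounded matrix $T$ has nilpotent reduction, then $\exp T$ is bounded and reduces to $\exp\bar T$.

**Lemma 3.1.** *The elements $n(Y)$ preserve $\mathfrak j$ and $\Omega$. Every $\xi=s+\zeta'+\tau^{-1}\zeta''$, with $\zeta'\in\mathfrak g'(\mathcal R)$ and $\zeta''\in\mathfrak g''(\mathcal R)$, can be written uniquely as*
$$\xi=n(Y_\xi)(s+\xi'),\qquad Y_\xi\in\mathfrak g''(\mathcal R),\quad \xi'\in\mathfrak g'(\mathcal R).$$
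*Modulo $\mathfrak m$ we have $Y_\xi\equiv\sigma^{-1}\zeta''$ and $\xi'\equiv\zeta'+Q(\zeta'')$, for a quadratic map $Q$ defined over $F$. The same holds over $\mathbb K$.*

*Proof.* By (3), the reduction of $\tau^{-1}\operatorname{ad}(\tau Y)\tau$ kills $\mathfrak g''$ and maps $\mathfrak g'$ into $\mathfrak g''$. The negative transpose of this operator is $A_Y=\tau\operatorname{ad}(\tau Y)\tau^{-1}$. So $\bar A_Y$ kills $\mathfrak g'$ and maps $\mathfrak g''$ into $\mathfrak g'$. Hence $n(Y)$ preserves $\mathfrak j$ and $\mathfrak j^\vee$, and
$$\tau\bigl(n(Y)(s+\xi')-s\bigr)=e^{A_Y}\xi'+\frac{e^{A_Y}-1}{A_Y}\sigma Y\equiv\xi'+\tfrac12A_Y\sigma Y+\sigma Y .$$

The reduction of the right side is a triangular polynomial isomorphism $\mathfrak g'\times\mathfrak g''\to\mathfrak g$ over $F$. Compose the left side with its inverse. On each ball of constant radius, the result is the identity plus a map whose size and Lipschitz constant are infinitesimal. The contraction mapping theorem, applied internally, shows that it is a bijection of the ball. The same proof works over each finite extension of $F$. ∎

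We write $n_\xi=n(Y_\xi)$.

**Lemma 3.2.** *If $g\in G(\mathbb K)$ and $\xi,g\xi\in\Omega_{\mathbb K}$, then $n_{g\xi}^{-1}\,g\,n_\xi\in G'(\mathbb K)$.*

*Proof.* The semisimple part of an element of $s+\mathfrak g'(\mathcal R_{\mathbb K})$ is $G'(\mathbb K)$-conjugate into $s+\mathfrak t(\mathcal R_{\mathbb K})$. So it suffices to show that $g(s+a_1)=s+a_2$, with $a_i\in\mathfrak t(\mathcal R_{\mathbb K})$, forces $g\in G'$.

Choose $u\in W$ with $u(s+a_1)=s+a_2$. Then $us-s$ is bounded. Averaging $s$ over the powers of $u$ gives a $u$-fixed element of $s+\mathfrak t(\mathcal R_{\mathbb K})$. The centralizer in $G$ of any element of $s+\mathfrak t(\mathcal R_{\mathbb K})$ is connected and has only roots of $G'$, so it lies in $G'$. Thus a representative $\dot u$ lies in $G'$, and so does $\dot u^{-1}g$. ∎

### 3.2. Choosing $s$

**Lemma 3.3.** *Some element of $\Xi$ is at bounded distance from a reduced element $s$.*

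*Proof.* Let $\mathcal T$ be the union of representatives of the finitely many $G(F)$-classes of Cartan subalgebras. Choose $\xi\in\Xi$ minimizing $\max(1,\operatorname{dist}(\xi,\mathcal T))$, and write this minimum as $|t|$ with $t\in\mathbb F$. It suffices to show that $t$ is bounded. Suppose it is not.

The element $\xi/t$ is at bounded distance from a reduced element $s_1$, with centralizer $G_1'$. By Lemma 3.1, $\xi/t=n(s_1+\zeta)$, where $n\in G(\mathcal R)$ and $\zeta\in\mathfrak g_1'(\mathcal R)$.

The semisimple part $\zeta_0$ of $\bar\zeta$ lies in a Cartan subalgebra $\mathfrak t_1$ of $\mathfrak g_1'$ defined over $F$, and $s_1\in\mathfrak t_1(\mathbb F)$. Choose $g_1\in G(F)$ with $g_1\mathfrak t_1\subset\mathcal T$. By the Jacobson–Morozov theorem, there is $g_2\in G_1'(F)$ with $|g_1(g_2\bar\zeta-\zeta_0)|<1$. Then $g=g_1g_2n^{-1}$ is bounded and $\operatorname{dist}(g\xi,\mathcal T)<|t|$. By Lemma 2.3, an element of $\Xi$ lies at bounded distance from $g\xi$. This contradicts minimality. ∎

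Fix this $s$, and the objects attached to it, for the rest of the paper.

## 4. Uniform admissibility and support

Let $A$ be a maximal split torus of $G'$. Choose $\mathcal O$-lattices $L'\subset\mathfrak g'(F)$ and $L''\subset\mathfrak g''(F)$ graded by the weights of $A$. For $m\ge0$ and $c\in\mathbb Z$, put
$$\Lambda(m,c)=\varpi^mL'\oplus\tau\varpi^cL'',\qquad J(m,c)=\exp\Lambda(m,c).$$
Shrink first $L''$ and then $L'$, so that
$$\langle s,[\tau L'',\tau L'']\rangle\subset p\mathcal O,\qquad [L',L']\subset p^2L',\qquad[L',L'']\subset p^2L'',\qquad L'\subset\mathfrak k,$$
and so that $s+\Lambda(0,0)^*$ meets $\Xi$. By (3), each $\Lambda(m,c)$ is a uniform lattice in $\mathfrak k$.

For $m,c\ge0$, put $\pi(m,c)=\pi[\Lambda(m,c),s]$, and let $d(m,c)$ be its internal dimension. These spaces increase with $m$ and $c$. By Lemma 2.3, $\pi(0,0)\ne0$. **Fix $J=J(0,0)$ and $0\ne v_0\in\pi(0,0)$.**

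Give $\mathfrak g$ the norm with unit ball $(L'\oplus L'')^*$. Then $\Lambda(m,c)^*$ consists of the elements $\zeta'+\tau^{-1}\zeta''$ with $|\zeta'|\le q^m$ and $|\zeta''|\le q^c$. By Lemma 3.1 there is a constant $C_0$ such that, for $c\ge0$,
$$|\zeta''|\le q^c\ \Longrightarrow\ |Y_\xi|\le C_0q^c\ \text{ and }\ |\xi'-\zeta'|\le C_0q^{2c}. \tag{4}$$

**Lemma 4.1.** *Fix $c\ge1$, let $m$ be large in terms of $c$, and put $\Lambda_0=\Lambda(m-c,0)$.*

(a) *$\pi(m,c)=\bigoplus\pi[\Lambda_0,\xi]$, where $\xi$ runs over the $q^{c\dim\mathfrak g}$ classes of $s+\Lambda(m,c)^*$ modulo $\Lambda_0^*$.*

*Let $\xi\in s+\Lambda(m,c)^*$ and $0\neq v\in\pi[\Lambda_0,\xi]$. Then:*

(b) *$|Y_\xi|\le C_0q^c$, $|\varpi^m\xi'|\le1$, and $\pi(n_\xi^{-1})v\in\pi[\Lambda_0,s+\xi']\subset\pi(m,0)$.*

(c) *For each homogeneous $G'$-invariant polynomial $f$ of positive degree on $\mathfrak g'$, we have $|f(\varpi^m\xi')|\le C_fq^{-c}$, with $C_f$ independent of $c,m,\xi$.*

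(d) *If $g\in G'(F)$ satisfies $\varpi^{c-1}(L'\oplus L'')\subset g(L'\oplus L'')$ and $|g\varpi^m\xi'|<1$, then $\pi(gn_\xi^{-1})v\in\pi(m-1,c)$.*

*Proof.* (a) For $m\ge2c$ we have $[\Lambda_0,\Lambda_0]\subset p^2\Lambda(m,c)$. So each $\psi_\xi$ is a character of $\exp\Lambda_0$ extending the character $\psi_s$ of $J(m,c)$. The number of these characters equals the index, so their sum is the induced representation.

(b) The bounds follow from (4). Modulo $\mathfrak m$, the operator $\tau^{-1}\operatorname{Ad}(n_\xi^{\pm1})\tau$ sends $Z'+Z''$ to $Z'+Z''\pm[Y_\xi,Z']$. For large $m$ we have $[Y_\xi,\varpi^{m-c}L']\subset L''$. So $n_\xi$ preserves $\Lambda_0$, and the claim follows.

(c) Since $\pi$ is irreducible, some element of $G(\mathbb F)$ intertwines $\pi(0,0)$ with $\pi[\Lambda_0,s+\xi']$. By (2), an element $\xi_1\in s+\xi'+\Lambda_0^*$ is conjugate to an element $\xi_2\in s+\Lambda(0,0)^*$. By Lemma 3.2, $f(\xi_1')=f(\xi_2')$. By (4), $|\xi_1'-\xi'|=O(q^{m-c})$ and $|\xi_2'|=O(1)$, with constants independent of $m$ and $c$. The estimate follows.

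(d) The vector lies in $\pi[g\Lambda_0,s+g\xi']$. We have $\Lambda(m-1,c)\subset g\Lambda_0$ and $g\xi'\in\Lambda(m-1,c)^*$. ∎

**Proposition 4.2.** *For all $m,c\ge0$, the number $d(m,c)$ is bounded. Moreover, there is a compact set $\mathcal C_{m,c}\subset G'(F)$ such that $(\pi(g)v,v')\ne0$, with $v,v'\in\pi(m,c)$, implies*
$$g=n(Y_1)\,g'\,n(Y_2)^{-1},\qquad |Y_i|\le C_0q^c,\quad g'\in\mathcal C_{m,c}. \tag{5}$$

*Proof.* **Step 1: the dimensions are comparable.** Apply Lemma 2.4 to the action of $G'$ on $\mathfrak g'$. Choose $c_0$ so large that the bounds in Lemma 4.1(c) for the generators are at most $\varepsilon$, and the lattice inclusion in (d) holds for every $g\in\mathcal F$. For $m$ beyond some $m_0$, each summand of $\pi(m,c_0)$ then embeds in $\pi(m-1,c_0)$. So $d(m,c_0)\le q^{c_0\dim\mathfrak g}d(m-1,c_0)$.

By (a) and (b), also $d(m,c)\le q^{c\dim\mathfrak g}d(m,0)$ for large $m$. Therefore, for each fixed $m$ and $c$,
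$$d(m,c)=O(d(m_0,c_0)). \tag{6}$$

**Step 2: Hecke operators.** Let $e$ be the projector onto $\pi(m,c)$, and suppose $e\pi(g)e\neq0$. By (2), (4) and Lemma 3.2, $g$ has the form (5) with some $g'\in G'(\mathbb F)$.

The Cartan decomposition gives a fixed compact set $\mathcal C\subset G'(F)$ such that $g'\in\mathcal Ca\mathcal C^{-1}$, where $a=\lambda(\varpi)$ for an internal cocharacter $\lambda$ of $A$. Thus $g=b_1ab_2^{-1}$, with $b_1,b_2$ in
$$\mathcal B=\{n(Y)h:|Y|\le C_0q^c,\ h\in\mathcal C\}.$$

Choose $\Lambda_1=\Lambda(m_1,c_1)$ so small that $b\Lambda_1\subset\Lambda(m,c)$ and $b^{-1}s-s\in\Lambda_1^*$ for all $b\in\mathcal B$. Put $e_1=e[\Lambda_1,s]$ and $T_\lambda=e_1\pi(\lambda(\varpi))e_1$. Then
$$e\pi(g)e=(e\pi(b_1)e_1)\;T_\lambda\;(e_1\pi(b_2^{-1})e). \tag{7}$$
Up to scalars, the outer factors range over a finite set. Indeed, the elements $n(Y)$ lie in some $J(m,-c')$, which contains $J(m,c)$ with finite index, and $\mathcal C$ is covered by finitely many cosets of $\exp\Lambda_1$.

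The nonzero weights of $A$ on $\mathfrak g$ cut $X_*(A)$ into finitely many closed chambers, each a finitely generated monoid. Fix one. Write $\Lambda_1=\Lambda_+\oplus\Lambda_-$, where $\Lambda_+$ carries the weights that are nonnegative on the chamber and $\Lambda_-$ carries the others. Both are subalgebras, and successive approximation gives $\exp\Lambda_1=\exp\Lambda_+\exp\Lambda_-$.

For $\lambda$ in the chamber, $\lambda(\varpi)^{\pm1}$ maps $\Lambda_\pm$ into itself and fixes $s$. Hence $T_\lambda T_{\lambda'}=T_{\lambda+\lambda'}$ within the chamber.

**Step 3: the dimensions are bounded.** A commutative algebra of $d\times d$ matrices with $l\ge1$ generators has dimension at most $d^{2-2^{1-l}}$ [Be]. By Burnside's theorem, the operators $e\pi(g)e$ span the endomorphisms of $\pi(m,c)$. So (7) gives
$$d(m,c)^2=O\bigl(d(m_1,c_1)^{2-\epsilon}\bigr)$$
for a constant $\epsilon>0$. Taking $(m,c)=(m_0,c_0)$ and using (6), we see that $d(m_0,c_0)$ is bounded. By (6), so is every $d(m,c)$.

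**Step 4: the support.** Since $\pi$ is supercuspidal and $G$ is semisimple, $T_\lambda$ is internally nilpotent for every nonzero generator $\lambda$ of a chamber. Its $d(m_1,c_1)$-th power therefore vanishes. Hence $T_\lambda=0$ outside a finite set of cocharacters, and (7) gives (5). ∎

## 5. Points of the support minimize norms

Put
$$E=\{\xi\in\mathfrak g:\langle\xi,Y\rangle=\eta(Y)\text{ for all }Y\in\mathfrak h\}.$$
This is an $H$-stable affine space over $\mathbb F$ with direction $\mathfrak h^\perp$. For $x=gH(\mathbb F)$, put $H_x=gHg^{-1}$ and $E_x=gE$. An *$x$-form* is an internal linear form $\ell$ on $\pi$ such that
$$\ell\circ\pi(\exp Y)=\psi(\langle\xi,Y\rangle)\,\ell\qquad(Y\in\mathfrak h_x\cap\mathcal D,\ \xi\in E_x).$$
If $\ell$ is an $x$-form, then $\ell\circ\pi(g^{-1})$ is a $gx$-form.

Let $\mathcal X$ be the set of $x\in G(\mathbb F)/H(\mathbb F)$ for which some $x$-form is nonzero on $v_0$. It is internal and $J$-stable. By Lemma 2.1, it contains the images of the supports of all the functions in Theorem B. We will contradict the choice of the $\pi_i$ by showing that **$J\backslash\mathcal X$ is finite.**

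Comparing characters on $\Lambda\cap\mathfrak h_x$ gives
$$\text{an $x$-form is nonzero on }\pi[\Lambda,\xi]\ \Longrightarrow\ (\xi+\Lambda^*)\cap E_x\ne\emptyset. \tag{8}$$
In particular $\Omega_x=\Omega\cap E_x$ is nonempty for $x\in\mathcal X$. Since $\mathcal R$ is a valuation ring, $\mathfrak j^\vee\cap\mathfrak h_x^\perp$ is a free direct summand of $\mathfrak j^\vee$. Choose a basis $\zeta_1,\dots,\zeta_d$ of it, where $d=\dim G/H$, and a point $\xi_0\in\Omega_x$. We use the coordinates
$$\xi=\xi_0+\sum z_i\zeta_i$$
on $E_x$. They identify $\Omega_x$ with $\mathcal R^d$.

For a free $\mathcal R$-lattice $M$, let $\|w\|_M$ be the largest valuation of a coordinate of $w$ in a basis of $M$.

**Proposition 5.1.** *Let $x\in\mathcal X$. Let $V$ be an algebraic representation of $G$ over $F$, let $w\in V(\mathbb F)$ be a nonzero $H_x$-eigenvector, and let $M\subset V(\mathbb F)$ be a $\mathfrak j$-stable free $\mathcal R$-lattice. There is a nonzero polynomial $\phi\in F[z_1,\dots,z_d]$ such that*
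$$\|gw\|_M\ge\|w\|_M$$
*whenever $g\in G(\mathbb K)$, $\xi\in\Omega_{x,\mathbb K}$, $\phi(\bar z(\xi))\ne0$ and $g\xi\in\Omega_{\mathbb K}$.*

*Proof.* Normalize $w$ so that $\|w\|_M=1$.

**Step 1: the structure of $M$.** The subalgebra of $\operatorname{End}_F(V)$ generated by $\mathfrak g'(F)$ is semisimple and is spanned by $G'(F)$. It acts on $M$, so $\mathfrak mM$ has a stable complement $V_0$. This is an algebraic $G'$-module over $F$, and $M=V_0\otimes_F\mathcal R$.

For $Y\in\mathfrak g''(\mathcal R)$, the operator induced by $\tau Y$ on $M/\mathfrak mM=V_0$ is nilpotent, because $\tau Y$ has infinitesimal eigenvalues. In particular $n(Y)$ preserves $M$. These operators commute by (3), and $G'(F)$ permutes them. So there is a $G'$-stable decomposition $V_0=\bigoplus V^i$ such that they map $V^i$ into $\bigoplus_{j<i}V^j$.

**Step 2: reduction to a claim about invariants.** Let $f$ be a bihomogeneous $G'$-invariant polynomial over $F$ on $V_0\oplus\mathfrak g'$. For $\xi\in\Omega_{\mathbb K}$, put $\tilde f(u,\xi)=f(n_\xi^{-1}u,\xi')$. By Lemma 3.2,
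$$\tilde f(gu,g\xi)=\tilde f(u,\xi)\qquad\text{if }\xi,g\xi\in\Omega_{\mathbb K}. \tag{9}$$

*Claim.* There are an $f$ of degree $a>0$ in the first variable and a point $\xi\in\Omega_x$ with $\tilde f(w,\xi)\notin\mathfrak m$.

Grant the claim. By Lemma 3.1 and Step 1, the reduction of $\tilde f(w,\xi)$ on $\Omega_{x,\mathbb K}$ is a polynomial $\phi$ over $F$ in $\bar z(\xi)$. By the claim, $\phi\ne0$. For $g$ and $\xi$ as in the statement,
$$1=\|\tilde f(w,\xi)\|=\|\tilde f(gw,g\xi)\|\le\|gw\|_M^a,$$
as required.

Suppose now that the claim is false.

**Step 3: choice of constants.** Apply Lemma 2.4 to $V_0\oplus\mathfrak g'$, with bihomogeneous generators, to get $\varepsilon$ and $\mathcal F$. Choose $c$ so large that the bounds in Lemma 4.1(c) are at most $\varepsilon$ for the generators involving only $\mathfrak g'$. Require also the lattice inclusion in Lemma 4.1(d) for all $g\in\mathcal F$. Then choose $m$ as in that lemma.

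Let $\theta$ act on $V^i$ by $\varpi^{-ri}$, and put $|u|_\theta=|\theta u|$. The map $\theta$ commutes with $G'$. By Step 1, if the constant $r$ is large, then $\tau Y$ has operator norm at most $|p|^2$ for $|\cdot|_\theta$ whenever $|Y|\le C_0q^c$. Thus
$$n(Y)\text{ is an isometry for }|\cdot|_\theta\text{ if }|Y|\le C_0q^c. \tag{10}$$

**Step 4: an $x$-form given by an integral.** Let $S$ be the open subgroup of $H_x(\mathbb F)$ internally generated by $\exp(\mathfrak h_x\cap\mathcal D)$. It is generated by compact elements, so its positive characters are trivial. Hence $S$ is unimodular, and it acts on $w$ by scalars of absolute value $1$. For the same reason, an $x$-form that is nonzero on $v_0$ transforms under $S$ by a unitary character $\chi$. By Lemma 2.2,
$$\ell_0(v)=\int_S\chi(h)^{-1}(\pi(h)v,v_0)\,dh$$
is an $x$-form with $\ell_0(v_0)\neq0$.

**Step 5: repeated contraction.** Let $\Gamma$ be the group of finite products of elements of $G'(F)$ and elements $n(Y)$. It preserves $\Omega$ and $M$. For each $k\ge0$ we construct $j_k\in\Gamma$ and $v_k\in\pi(m,c)$ with
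$$\ell_0(\pi(j_k^{-1})v_k)\ne0,\qquad|j_kw|_\theta\le q^{-k}|w|_\theta. \tag{11}$$
Start with $j_0=1$ and the given $v_0$.

Given $j_k$ and $v_k$, the $j_kx$-form $\ell_0\circ\pi(j_k^{-1})$ is nonzero on a vector $v$ in one of the summands $\pi[\Lambda_0,\xi]$ of Lemma 4.1(a). By (8), we may choose the representative $\xi$ in $E_{j_kx}$. Then $j_k^{-1}\xi\in\Omega_x$.

Put $u=n_\xi^{-1}j_kw$. Since the claim is false, (9) shows that $f(u,\xi')\in\mathfrak m$ for every invariant $f$ of positive degree in the first variable. Since $\|u\|_M=1$, there is $\lambda\in F^\times$ with $|\lambda\theta u|=1$. Consider the point
$$(\lambda\theta u,\ \varpi^m\xi')$$
of the unit ball. The generators involving $V_0$ are infinitesimal there, because their composites with $\theta$ are again invariants. The other generators are at most $\varepsilon$ there, by Lemma 4.1(c).

So some $g\in\mathcal F$ satisfies $|gu|_\theta\le q^{-1}|u|_\theta$ and $|g\varpi^m\xi'|<1$. Put
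$$j_{k+1}=gn_\xi^{-1}j_k,\qquad v_{k+1}=\pi(gn_\xi^{-1})v.$$
Lemma 4.1(d) gives $v_{k+1}\in\pi(m,c)$. By (10), $|u|_\theta=|j_kw|_\theta$. So (11) holds for $k+1$.

**Step 6: contradiction.** By (11) and the definition of $\ell_0$, there is $h\in S$ with $(\pi(j_kh^{-1})v_0,v_k)\ne0$. By Proposition 4.2,
$$j_k=n(Y_1)\,g'\,n(Y_2)^{-1}h,$$
with $|Y_i|\le C_0q^c$ and $g'$ in a compact set independent of $k$. By (10) and Step 4, $|j_kw|_\theta\ge C^{-1}|w|_\theta$ for a constant $C$ independent of $k$. This contradicts (11) for large $k$, and proves the claim. ∎

## 6. Finitely many types of generic orbits

For $x\in\mathcal X$, give $\mathbb K(E_x)=\mathbb K(z_1,\dots,z_d)$ the Gauss valuation: the value of a polynomial is the largest valuation of a coefficient. Write $x=g_xH(\mathbb F)$, and transport this valuation to $\mathbb K(E)$ by $g_x$. Let $\beta_x$ be its restriction to the field of invariants $\mathbb K(E)^H$.

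**Proposition 6.1.** *The valuations $\beta_x$, for $x\in\mathcal X$, form a finite set.*

Let $\mathbb K_0\subset\mathbb K(E)^H$ be the field generated by the restrictions of the $G$-invariant polynomials on $\mathfrak g$. A valuation has finitely many extensions to a finite field extension. So the proposition follows from the next two lemmas.

The first is the coisotropy of spherical varieties (see [V2]), which we prove in the twisted form that we need. It is the only place where the proof of Theorem B uses sphericity.

**Lemma 6.2.** *The extension $\mathbb K(E)^H/\mathbb K_0$ is finite.*

*Proof.* We work over $\mathbb K$. Let $O$ be an adjoint orbit and $\mathrm{Fl}$ the variety of Borel subalgebras. Consider the pairs $(\xi,\mathfrak b)$ with $\xi\in O\cap E\cap\mathfrak b$.

For fixed $\mathfrak b$, the set $O\cap\mathfrak b$ lies in finitely many cosets of $\mathfrak b^\perp$. So the possible $\xi$ form a set of dimension at most $\dim(\mathfrak h+\mathfrak b)^\perp$, which is the codimension of $H\mathfrak b$ in $\mathrm{Fl}$. Since $H$ has finitely many orbits on $\mathrm{Fl}$, the variety of pairs has dimension at most $\dim\mathrm{Fl}$. For fixed $\xi$, the possible $\mathfrak b$ form a variety of dimension $\dim\mathrm{Fl}-\frac12\dim O$ [St]. Hence
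$$\dim(O\cap E)\le\tfrac12\dim O.$$

Let $E^0\subset E$ be the dense open $H$-stable set on which $\dim([\mathfrak g,\xi]+\mathfrak h^\perp)$ is maximal. This maximum is the dimension of the image of the action map $G\times E\to\mathfrak g$. Let $\xi\in E^0$ and $O=G\xi$. The fibre of the action map over $\xi$ has dimension $\dim G_\xi+\dim(O\cap E)$. So the theorem on dimensions of fibres gives
$$\dim(O\cap E)\ge\dim([\mathfrak g,\xi]\cap\mathfrak h^\perp)=\dim O-\dim H\xi.$$
The equality holds because $[\mathfrak g,\xi]\cap\mathfrak h^\perp$ is the symplectic orthogonal of $[\mathfrak h,\xi]$ in $T_\xi O$.

The two inequalities give $\dim H\xi\ge\dim(O\cap E)$. Thus $O\cap E^0$ is a finite union of $H$-orbits. Each fibre of $\mathfrak g\to\mathfrak t/W$ contains finitely many adjoint orbits. So an $H$-invariant rational function takes finitely many values on each fibre of $E^0\to\mathfrak t/W$, and is therefore algebraic over $\mathbb K_0$. The extension is finitely generated, hence finite. ∎

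The second lemma says that the eigenvalues of a generic point of $\Omega_x$ cannot be confined to a ball of infinitesimal radius.

**Lemma 6.3.** *There are at most $|W|$ possibilities for the restriction of $\beta_x$ to $\mathbb K_0$.*

*Proof.* Extend the Gauss valuation to an algebraic closure $\mathbb L$ of $\mathbb K(z)$. The derivations $\partial_i=\partial/\partial z_i$ satisfy
$$\|\partial_iP\|\le\|P\|\qquad(P\in\mathbb L). \tag{12}$$
This is clear on $\mathbb K(z)$. The value group is divisible and the residue characteristic is zero, so the valuation ring of $\mathbb L$ is the strict henselization of that of $\mathbb K(z)$. Being ind-étale, it is stable under the $\partial_i$. Every element of $\mathbb L^\times$ is an element of $\mathbb K^\times$ times a unit, and (12) follows.

Let $\xi=\xi_0+\sum z_i\zeta_i$ be the generic point. Write its Jordan decomposition as $\xi=\gamma(a+b)$, with $\gamma\in G(\mathbb L)$, $a\in\mathfrak t(\mathbb L)$ and $b$ nilpotent. We may assume $\|a-s\|\le1$. Indeed, this is possible for all points of $\Omega_{\mathbb K}$ by Lemma 3.1, and $\mathbb L$ is an elementary extension of $\mathbb K$.

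Let $\mathfrak l$ be the centralizer of $a$, and $\mathfrak z$ its centre. Both are defined over $\bar F$. We identify $\mathfrak z^*$ with $\mathfrak z$ by the Killing form.

**Step 1: $a$ lies in an affine subspace.** We have
$$\gamma^{-1}\zeta_i=\partial_ia+\partial_ib+[\gamma^{-1}\partial_i\gamma,\,a+b].$$
Here $\partial_ia\in\mathfrak z$, and the other two terms are orthogonal to $\mathfrak z$. Hence
$$\langle\partial_ia,Z\rangle=\langle\zeta_i,\gamma Z\rangle\qquad(Z\in\mathfrak z(\mathbb L)). \tag{13}$$

By Chevalley's theorem, choose a representation $V$ over $F$ and $w\in V(\mathbb F)$ such that $H_x$ is the stabilizer of the line through $w$. Write $w=\sum w_\nu$, where $0\ne w_\nu\in\gamma V_\nu$ and the $V_\nu$ are weight spaces of $\mathfrak z$.

By (13), $Z$ is orthogonal to all the $\partial_ia$ exactly when $\gamma Z\in\mathfrak h_x$. This holds exactly when $Z$ is orthogonal to all differences of the weights occurring in $w$. So the span of the $\partial_ia$ has a basis $\nu_1,\dots,\nu_r\in\mathfrak z(\bar F)$ consisting of such differences.

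Choose linear forms $\nu_j^*$ on $\mathfrak t$, defined over $\bar F$ and dual to the $\nu_j$. Put $y_j=\nu_j^*(a-s)$. Then $a_0=a-\sum y_j\nu_j$ is killed by every $\partial_i$. Thus
$$a=a_0+\sum y_j\nu_j,\qquad a_0\in s+\mathfrak t(\mathcal R_{\mathbb K}),\qquad\|y_j\|\le1.$$

**Step 2: a derivative estimate.** We show that every polynomial $Q$ over $\mathbb K$ in $r$ variables satisfies
$$\|(\partial Q/\partial y_j)(y)\|\le\|Q(y)\|. \tag{14}$$
Put $P=Q(y)$, and choose $Z\in\mathfrak z(\mathbb L)$ with $\langle\nu_j,Z\rangle=(\partial Q/\partial y_j)(y)$ for all $j$. By (13) and the chain rule, $\partial_iP=\langle\zeta_i,\gamma Z\rangle$.

Choose $Y_i\in\mathfrak j$ dual to the $\zeta_i$, and put $Y=\sum(\partial_iP)Y_i$. Then $Y-\gamma Z\in\mathfrak h_x$, and $Y\in P\,\mathfrak j_{\mathbb L}$ by (12). Since $\gamma Z$ commutes with $\xi$ and $E_x$ is $H_x$-stable, we have $[Y,\xi]\in\mathfrak h_x^\perp$. Also $[Y,\xi]\in P\,\mathfrak j^\vee_{\mathbb L}$. Therefore
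$$-[Y,\xi]=\sum c_i\zeta_i,\qquad\|c_i\|\le\|P\|.$$

Put $\delta=\sum c_i\partial_i$, and let $\nabla=\delta+Y$ act on $V(\mathbb L)$. In coordinates over $F$, (12) and the inclusion $\mathfrak j\subset\mathfrak g(\mathcal R)$ give $\|\nabla u\|\le\|P\|\,\|u\|$.

We have $\gamma^{-1}\nabla\gamma=\delta+N$ for some $N\in\mathfrak g(\mathbb L)$. The identity $\delta\xi+[Y,\xi]=0$ becomes $\delta(a+b)+[N,a+b]=0$. Since $\operatorname{ad}(a+b)$ preserves $\mathfrak l$ and is invertible on $\mathfrak l^\perp$, this forces $N\in\mathfrak l$. So $\nabla$ preserves each $\gamma V_\nu$.

Now $\delta w=0$, so $\nabla w=Yw=(\gamma Z)w+\kappa w$ for some $\kappa\in\mathbb L$. Comparing components gives
$$\nabla w_\nu=(\langle\nu,Z\rangle+\kappa)\,w_\nu.$$
Hence $\|\langle\nu,Z\rangle+\kappa\|\le\|P\|$ for each $\nu$ occurring in $w$. Taking differences proves (14).

**Step 3: conclusion.** Suppose $Q$ has bounded coefficients and nonzero reduction. Some iterated derivative of $\bar Q$ is a nonzero constant, so (14) gives $\|Q(y)\|=1$.

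Therefore the Zariski closure of $a$ over $\mathbb K$ is $\mathfrak a=a_0+\sum\mathbb K\nu_j$. Moreover, for every polynomial $f$ on $\mathfrak t$,
$$\|f(a)\|=\max\{\|f(a')\|:a'\in\mathfrak a\cap(s+\mathfrak t(\mathcal R_{\mathbb K}))\}.$$
So $\mathfrak a$ determines $\beta_x$ on $\mathbb K_0$. The image of $\mathfrak a$ in $\mathfrak t/W$ is the closure of the image of $E$, which does not depend on $x$. This leaves at most $|W|$ possibilities for $\mathfrak a$. ∎

## 7. Counting the orbits

Fix a representation $V$ and $w\in V(F)$ such that $H$ is the stabilizer of the line through $w$. This embeds $X=G/H$ in $\mathbb P(V)$. Let $V_k\subset\operatorname{Sym}^kV$ be the $G$-module generated by $w^k$. Its dual is the degree $k$ part of the homogeneous coordinate ring of $X$.

For $x\in\mathcal X$, put $w_x=g_xw$. Let $M_k(x)$ be the smallest $\mathfrak j$-stable $\mathcal R$-module containing $w_x^k$. Each element of $\mathfrak j$ has characteristic polynomial with coefficients in $\mathcal R$. So the Poincaré–Birkhoff–Witt and Cayley–Hamilton theorems show that $M_k(x)$ is finitely generated. It is thus a free lattice in $V_k(\mathbb F)$.

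For $f\in\mathbb F[G]$, let $\rho(f)$ be the largest valuation of a Taylor coefficient of
$$Y\mapsto f(\exp\tau Y),\qquad Y\in\mathfrak g.$$
The maximum exists by the same finite generation argument. Since $F[[Y]]$ is a domain, $\rho$ extends to a valuation on $\mathbb F(G)$, whose residue field embeds in the fraction field of $F[[Y]]$.

Let $\rho_x$ be the valuation on $\mathbb F(X)$ obtained from $\rho$ through the map $g\mapsto gx$. By symmetrization, the Taylor coefficients of $\exp(\tau Y)w_x^k$ generate $M_k(x)$. Hence, for nonzero $f_1,f_2\in V_k^*(\mathbb F)$,
$$\rho_x(f_1/f_2)=\max_{M_k(x)}\|f_1\|\Big/\max_{M_k(x)}\|f_2\|. \tag{15}$$

**Lemma 7.1.** *If $x,y\in\mathcal X$ and $\beta_x=\beta_y$, then $\rho_x=\rho_y$.*

*Proof.* Fix $k$. Apply Proposition 5.1 to $(x,w_x^k)$ with each of the lattices $M_k(x)$ and $M_k(y)$. Let $\phi_x$ be the product of the two resulting polynomials. Define $\phi_y$ in the same way.

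Embed the two valued copies of $\mathbb K(E)$ in one algebraically closed valued field, so that the embeddings agree on $\mathbb K(E)^H$. This gives two points of $E$, generic over $\mathbb K$, at which all invariant rational functions agree. By Rosenlicht's theorem, invariant rational functions separate generic orbits. So the two points are $H$-conjugate.

Translate these points by $g_x$ and $g_y$. Over the larger field, we obtain $g$ and $\xi$ with
$$gx=y,\qquad\xi\in\Omega_x,\qquad g\xi\in\Omega_y,\qquad\|\phi_x(z(\xi))\|=\|\phi_y(z(g\xi))\|=1.$$
These are first-order conditions, so they also have a solution over $\mathbb K$.

Proposition 5.1, applied to $g$ and to $g^{-1}$, gives $\|gw_x^k\|_M=\|w_x^k\|_M$ for both $M=M_k(x)$ and $M=M_k(y)$. Write $gw_x^k=\lambda w_y^k$, and choose $\lambda_0\in\mathbb F$ with $\|\lambda_0\|=\|\lambda\|$. Then $\lambda_0w_y^k\in M_k(x)$ and $w_x^k\in\lambda_0M_k(y)$. So $M_k(x)=\lambda_0M_k(y)$. Since $k$ was arbitrary, (15) gives $\rho_x=\rho_y$. ∎

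**Lemma 7.2.** *For fixed $x\in\mathcal X$, the set $\{y\in\mathcal X:\rho_y=\rho_x\}$ meets at most countably many $J$-orbits.*

*Proof.* Let $\Bbbk$ be the residue field of $\rho$. The matrix entries of $g$, and the coordinates of $\tau(gs-s)$, are functions on $G$ with $\rho\le1$. At $Y=0$, their reductions have differentials $Y'+Y''\mapsto Y'$ and $Y'+Y''\mapsto\bar\sigma Y''$. So $\Bbbk$ contains $\dim G$ power series with independent differentials.

The residual transcendence degree of an extension of valued fields is at most its transcendence degree. So these series form a transcendence basis of $\Bbbk/F$. Two consequences follow.

- The residue field of $\rho_x$ has transcendence degree $d=\dim X$. Indeed, $\Bbbk$ has transcendence degree at most $\dim G-d$ over it.
- By the chain rule, algebraically independent elements of $\Bbbk$ have generically independent differentials in $Y$.

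Choose $u_1,\dots,u_d\in\mathbb F(X)$ that are units for $\rho_x$ and have algebraically independent residues. The rational map $u=(u_1,\dots,u_d):X\dashrightarrow\mathbb A^d$ is dominant, and hence generically finite.

Let $\rho_y=\rho_x$. Write $u_i(\exp(\tau Y)y)=f_i(Y)/f_0(Y)$, where each $f_i$ is a linear form of norm $1$ on some $M_k(y)$, evaluated at $\exp(\tau Y)w_y^k$. A basis of $\mathfrak j$ acts on $M_k(y)$ by bounded matrices. So the coefficients of degree $l$ of the internal series $f_i$ have absolute value at most $C^{l+1}$, for a constant $C$ and all $l$. In particular the series $\bar f_i$ converge near $0$.

The ratios $\bar f_i/\bar f_0$ are algebraically independent. So there is an $F$-point $Y_0\in L'\oplus L''$, as close to $0$ as we wish, at which $\bar f_0\ne0$ and the Jacobian of these ratios has rank $d$. Thus $f_0(Y_0)$ and a maximal minor of the Jacobian of $(f_i/f_0)$ at $Y_0$ are not infinitesimal. Hensel's lemma, applied internally with the above bounds on coefficients, shows that $u(Jy)$ contains a ball in $\mathbb F^d$ with centre in $F^d$ and constant positive radius.

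There are countably many such balls. Each is Zariski dense, so it contains a point over which $u$ has a finite fibre. Distinct $J$-orbits are disjoint, so each ball lies in the image of only finitely many of them. ∎

**End of the proof of Theorem B.** By Proposition 6.1 and Lemma 7.1, only finitely many valuations $\rho_x$ occur for $x\in\mathcal X$. By Lemma 7.2, the internal set $J\backslash\mathcal X$ is at most countable. An ultraproduct over a nonprincipal ultrafilter on $\mathbb N$ is either finite or uncountable. So $J\backslash\mathcal X$ has some finite cardinality $C$.

By Łoś's theorem, for infinitely many $i$ the components of $(J,v_0)$ satisfy the conclusion of Theorem B for $(\pi_i,\chi_i)$ with at most $C$ double cosets. This contradicts the choice of the $(\pi_i,\chi_i)$. Theorem B follows, and with it Theorem A and Corollary C. ∎
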